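\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\title{Small rotating disks in a viscous incompressible fluid\\ and point vortex dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Finitely many neutrally buoyant disks move in a planar Navier--Stokes fluid with the no-slip condition, each driven by a constant torque. We let their radius tend to zero at fixed viscosity $\nu$. A disk with torque $M$ becomes a point vortex of circulation $M/(2\nu)$, and the limit is the viscous vortex-wave system. If the ambient flow is irrotational, it is the Helmholtz--Kirchhoff system. Neither the torques nor the data are assumed small.

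The energy is unbounded in this limit, and the rotation is a scale-critical perturbation. We control it by a weighted estimate near each disk, valid at every Reynolds number. As a consequence, solutions of the Euler equations are limits of fluid-solid flows with fixed viscosity.
\end{abstract}

\section{Introduction}

This paper concerns rigid disks which spin in a viscous fluid while their radius tends to zero. We start with the equations.

\subsection{The fluid-solid system}

The disks are $\mathcal S_i^\e(t)=\overline{B(h_i^\e(t),\e)}$, $1\le i\le N$, with angles of rotation $\theta_i^\e(t)$. The fluid fills their complement $\mathcal F^\e(t)$ in $\R^2$. Fluid and solids have density one, so each disk has mass $m^\e=\pi\e^2$ and moment of inertia $J^\e=\pi\e^4/2$. A constant torque $M_i\in\R$ acts on the $i$-th disk. The equations are
\begin{equation}\label{FS}
\begin{aligned}
&\partial_tu^\e+(u^\e\cdot\nabla)u^\e-\div\sigma(u^\e,p^\e)=0,\qquad \div u^\e=0&&\text{in }\mathcal F^\e(t),\\
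&u^\e=(h_i^\e)'+(\theta_i^\e)'(x-h_i^\e)^\perp&&\text{on }\partial\mathcal S_i^\e(t),\\
&m^\e(h_i^\e)''=-\int_{\partial\mathcal S_i^\e}\sigma n,\qquad
J^\e(\theta_i^\e)''=M_i-\int_{\partial\mathcal S_i^\e}(x-h_i^\e)^\perp\cdot\sigma n,
\end{aligned}
\end{equation}
with $u^\e\to0$ at infinity. Here $\sigma(u,p)=2\nu D(u)-pI_2$, $D(u)$ is the symmetric gradient, $n$ points out of the fluid, and $x^\perp=(-x_2,x_1)$. We extend $u^\e$ to each disk by its rigid velocity.

For $h=(h_1,\dots,h_N)$, let
\[
\V(h)=\{\varphi\in H^1(\R^2)\ ;\ \div\varphi=0,\ D(\varphi)=0\text{ in each }B(h_i,\e)\}.
\]
A field which is rigid in $B(h_i,\e)$ is written there as $\ell_i(\varphi)+\Omega_i(\varphi)(x-h_i)^\perp$. We set
\[
H(x)=\frac{x^\perp}{2\pi|x|^2},\qquad H_\e(x)=\frac{x^\perp}{2\pi\max(|x|,\e)^2},\qquad \gamma_i=\frac{M_i}{2\nu}.
\]
For $N=1$, the Rankine vortex $\gamma_1H_\e$ is a steady solution of \eqref{FS}.

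Fix distinct initial positions $h_{i,0}$ and a bounded, compactly supported function $\omega_0$. The initial velocity $u_0^\e$ is divergence free and rigid in each $B(h_{i,0},\e)$. We assume that, for some $\kappa\in(0,1)$ and $C_0>0$,
\begin{equation}\label{data}
\Big\|u_0^\e-\sum_i\gamma_iH_\e(\cdot-h_{i,0})-H*\omega_0\Big\|_{H^1(\R^2)}\le C_0\e^\kappa .
\end{equation}
Such data always exist, see Section~\ref{sec:ex}.

\begin{Definition}\label{def}
A weak solution on $[0,T]$ is a pair $(u^\e,h^\e)$ with the following properties. The path $h^\e$ is Lipschitz, $h_i^\e(0)=h_{i,0}$, and the disks are disjoint. The field $u^\e$ is divergence free and rigid in the disks, with $(h_i^\e)'=\ell_i(u^\e)$ and $u^\e-u_0^\e\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$. Finally,
\begin{equation}\label{weak}
\int_0^T\!\!\int_{\R^2}\Big(-u^\e\cdot\big(\partial_t\varphi+(u^\e\cdot\nabla)\varphi\big)+2\nu D(u^\e):D(\varphi)\Big)
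=\int_{\R^2}u_0^\e\cdot\varphi(0)+\sum_iM_i\int_0^T\Omega_i(\varphi)
\end{equation}
for every \emph{admissible} $\varphi$, that is, every compactly supported $\varphi\in L^2(0,T;H^1)\cap H^1(0,T;L^2)$ with $\varphi(t)\in\V(h^\e(t))$ and $\varphi(T)=0$. We put $(\theta_i^\e)'=\Omega_i(u^\e)$.
\end{Definition}

Weak solutions exist and can be continued until two disks touch (Lemma~\ref{lem:fixed}).

\subsection{Massless rotors in the whole plane}

Lacave and Takahashi \cite{LT} proved that one torque-free disk of fixed density has no effect on the fluid as $\e\to0$, for small data in $L^2$. Large data and general shapes were then treated by He and Iftimie \cite{HI} for a dense body, and by Feireisl, Roy and Zarnescu \cite{FRZ} for several bodies. Bravin and Ne\v casov\'a \cite{BN} studied the limit trajectory of a light body. In these works the circulation around the bodies vanishes in the limit, and the fluid solves the Navier--Stokes equations in $\R^2$. A collective effect of many heavy bodies is studied in \cite{BFRZ}. For a fixed obstacle, \cite{ILL} allows a small initial circulation, which diffuses into the fluid. The case of a non-zero circulation around a moving disk is raised in \cite[Remark 2.4]{LT}.

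In an ideal fluid the circulation is conserved, and small bodies become point vortices. This was shown by Glass, Lacave and Sueur \cite{GLS1,GLS2}, by Glass, Munnier and Sueur \cite{GMS}, and for several bodies by Glass and Sueur \cite{GS}. In a viscous fluid a point vortex spreads, and vortex dynamics is recovered by letting $\nu\to0$: see Gallay \cite{Ga}, and \cite{NN,Ng} for the vortex-wave system. On the other hand, physicists have observed that planar rotors obey the point vortex equations when inertia is neglected \cite{LJJP,LV}.

We show that the ideal fluid picture holds at any fixed viscosity, with full inertia, when the circulations are sustained by torques. The limit is the \emph{viscous vortex-wave system}
\begin{equation}\label{VW}
\begin{aligned}
&\partial_t\omega+\div(\omega u)=\nu\Delta\omega,\qquad u=v+\sum_j\gamma_jH(\cdot-h_j),\qquad v=H*\omega,\\
&h_i'=v(t,h_i)+\sum_{j\ne i}\gamma_jH(h_i-h_j),\qquad \omega(0)=\omega_0,\quad h_i(0)=h_{i,0}.
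\end{aligned}
\end{equation}
A system of this form serves as an intermediate model in \cite{NN}. By a solution on $[0,T]$ we mean a distributional one such that the $h_i$ are Lipschitz and distinct, $\omega\in L^\infty(0,T;L^1\cap L^\infty)$, and $(1+|x|)\omega\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$.

\begin{Theorem}\label{main}
Let $\nu>0$, $N\ge1$ and $M_1,\dots,M_N\in\R$ be arbitrary. System \eqref{VW} has a unique maximal solution on an interval $[0,T^*)$. If $T^*<\infty$, then $\inf_{t<T^*}\min_{i\ne j}|h_i-h_j|=0$.

Assume \eqref{data} and let $T<T^*$. For $\e$ small, every maximal weak solution of \eqref{FS} is defined on $[0,T]$. As $\e\to0$,
\begin{gather*}
h^\e\to h\ \text{ in }H^1(0,T),\qquad 2\pi\e^2(\theta_i^\e)'\to\gamma_i\ \text{ in }L^2(0,T),\\
u^\e-\sum_i\gamma_iH_\e(\cdot-h_i^\e)\to v\ \text{ in }C([0,T];L^2_{\rm loc}).
\end{gather*}
In particular $u^\e\to u$ in $C([0,T];L^q_{\rm loc})$ for $1\le q<2$.

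If $\omega_0=0$, then $h$ solves the Helmholtz--Kirchhoff system $h_i'=\sum_{j\ne i}\gamma_jH(h_i-h_j)$, and for every $\kappa'<\kappa$,
\begin{equation}\label{rate}
\|h^\e-h\|_{H^1(0,T)}+\sup_{[0,T]}\Big\|u^\e-\sum_i\gamma_iH_\e(\cdot-h_i^\e)\Big\|_{L^2(\R^2)}\le C\e^{\kappa'}.
\end{equation}
\end{Theorem}

To our knowledge, this is the first derivation of point vortex dynamics from the no-slip Navier--Stokes equations at fixed viscosity. Taking many disks gives the following.

\begin{Corollary}\label{cor}
Fix $\nu,T>0$. Let $u^E$ be the solution of the Euler equations whose initial vorticity is a smooth, compactly supported probability density. There are radii $\e_N\to0$ and solutions $u^N$ of \eqref{FS}, with $N$ disks and $M_i=2\nu/N$, such that $u^N\to u^E$ in $C([0,T];L^q_{\rm loc})$ for $1\le q<2$.
\end{Corollary}

The dissipation in \eqref{FS} is of order $\e^{-2}$, so the energy estimate of \cite{LT} is of no use here. An estimate relative to the Rankine vortices contains the term $\gamma_i\int w\otimes w:\nabla H$. It has the same scaling as the dissipation. Since Hardy's inequality fails in the plane, it cannot be absorbed even for small $\gamma_i/\nu$, see \cite{Gu}.

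We proceed in two steps. First we subtract the Rankine vortices and a vorticity transported by the exact velocity, in the spirit of \cite{Ga}. The remainder solves a homogeneous linear equation. Then we prove that its low angular modes cannot concentrate near a disk, which makes the critical term small. As in \cite{EHL}, the first mode reduces to a scalar problem with a local boundary condition. For the others we need that an integral of a Bessel function does not vanish. This integral was introduced by Maekawa \cite{Ma} for slow rotation, see also \cite{Hi}. We treat it for all values of $\gamma_i/\nu$.

\subsection{Plan of the paper}

Section~\ref{sec:ex} gives examples of initial data. Section~\ref{sec:est} contains the uniform estimates, and Section~\ref{sec:proof} the passage to the limit. The result on Bessel functions is proved in Section~\ref{sec:bessel}, which is independent of the rest. The last section discusses the hypotheses.

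\section{Examples of initial conditions}\label{sec:ex}

We make a field rigid by truncating its stream function, as in \cite{ILL,LT}. Let $\chi$ be a smooth radial function with $0\le\chi\le1$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Let $\Pi_\e$ be the orthogonal projection of $L^2(B(0,2\e))$ onto the affine functions, and set
\[
\mathcal C_\e[\Psi]=\nabla^\perp\big(\chi(\cdot/\e)(\Pi_\e\Psi-\Psi)\big).
\]

\begin{Lemma}\label{lem:corr}
Let $a\in(0,1)$, $p=2/a$ and $V=\nabla^\perp\Psi$. In $B(0,\e)$, the field $V+\mathcal C_\e[\Psi]$ equals the constant vector $\bar\ell=\nabla^\perp\Pi_\e\Psi$. Moreover,
\[
\|\mathcal C_\e[\Psi]\|_{L^\infty\cap H^1}+|\bar\ell-V(0)|\le C\e^{1-a}\|\nabla V\|_{L^p(B(0,2\e))},\qquad
\|\mathcal C_\e[\Psi]\|_{H^{-1}}\le\|\Psi\|_{L^2(B(0,2\e))}.
\]
\end{Lemma}

\begin{proof}
By the Poincar\'e and Morrey inequalities and scaling, $f=\Psi-\Pi_\e\Psi$ satisfies $|f|+\e|\nabla f|\le C\e^{2-a}\|\nabla V\|_{L^p}$ in $B(0,2\e)$. Also $\|\nabla^2f\|_{L^2}\le C\e^{1-a}\|\nabla V\|_{L^p}$ there. This gives the first bound. The second follows from $\|f\|_{L^2}\le\|\Psi\|_{L^2}$.
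\end{proof}

\begin{Example}\label{ex}
Let $\Psi_i$ be a stream function of $\big(H*\omega_0+\sum_{j\ne i}\gamma_jH_\e(\cdot-h_{j,0})\big)(h_{i,0}+\cdot)$. Then
\[
u_0^\e=H*\omega_0+\sum_i\big(\gamma_iH_\e+\mathcal C_\e[\Psi_i]\big)(\cdot-h_{i,0})
\]
is rigid in the disks and satisfies \eqref{data} for every $\kappa<1$. It has finite energy when $\sum_i\gamma_i+\int\omega_0=0$.
\end{Example}

\begin{Example}
Take $\omega_0=0$ and two disks at distance $d$, with torques $M$ and $-M$. In the limit the pair translates for all time at the speed $|M|/(4\pi\nu d)$.
\end{Example}

\section{Uniform estimates}\label{sec:est}

Fix $T>0$, a number $d>0$ smaller than the initial distances between the centers, and a maximal weak solution. Let $T_\e\le T$ be the largest time up to which $|h_i^\e-h_j^\e|\ge d$ for all $i\ne j$. By the scaling of the equations we may assume $\nu=1$ and $d=8$. We also fix
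\[
0<a<\min\Big(\frac\kappa3,\frac{1-\kappa}2\Big),\qquad p=\frac2a .
\]
In this section we work on $[0,T_\e]$ and drop the superscript $\e$. Constants do not depend on $\e$ unless stated.

\subsection{Change of unknown and energy estimate}

We first record two facts at fixed $\e$. They are of a standard kind, see \cite{DE,TT,FH}. We say that $\partial_tw=F$ \emph{on $\V(h)$} if this equation and its initial condition hold against all admissible test functions.

\begin{Lemma}\label{lem:fixed}
\emph{(i)} Weak solutions exist, and can be continued as long as the gaps between the disks are bounded below.

\emph{(ii)} Let $w\in L^\infty L^2\cap L^2H^1$, with $w(t)\in\V(h(t))$, satisfy $\partial_tw=F$ on $\V(h)$ with $F\in L^2H^{-1}$. Then $w\in C_tL^2$ and $\frac12\frac d{dt}\|w\|_{L^2}^2=\langle F,w\rangle$.
\end{Lemma}

\begin{proof}
For $h$ near a configuration $h^0$ of disjoint disks, take area preserving diffeomorphisms $\Phi_h$, smooth in $(h,x)$, equal to the identity outside a compact set and to the translation by $h_i-h_i^0$ near the $i$-th disk. Time-one flows of truncated translations will do. The push-forward $\Phi_{h*}$ is an isomorphism from $\V(h^0)$ onto $\V(h)$.

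(i) Let $U$ be a smooth circular field which vanishes on a large ball containing the disks and equals $(\sum\gamma_i+\int\omega_0)H$ near infinity. Let $(e_k)$ be a basis of $\V(h^0)$. The Galerkin scheme $u=U+\sum_{k\le K}a_k(t)\Phi_{h(t)*}e_k$, $h_i'=\ell_i(u)$, tested against the $\Phi_{h(t)*}e_k$, is a system of ordinary differential equations. Testing with $u-U$ gives
\[
\frac d{dt}\|u-U\|_{L^2}^2+\|\nabla(u-U)\|_{L^2}^2\le C_\e\big(1+\|u-U\|_{L^2}^2\big).
\]
Thus $h'$ is bounded, on a time interval which depends only on the gaps and on the initial energy. The functions $\int u\cdot\Phi_{h*}e_k$ are equicontinuous in time, so the approximations are compact in $L^2_{t,x}$ locally. Their limit is a weak solution, and the construction can be restarted.

(ii) After pull-back by $\Phi_{h(t)}$, the space is fixed and the $L^2$ scalar product becomes a Lipschitz function of $t$. The usual proof by mollification in time applies, the commutator being handled by Friedrichs' lemma.
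\end{proof}

Let $\omega$ be the solution of the linear equation
\begin{equation}\label{lin}
\partial_t\omega+u\cdot\nabla\omega=\Delta\omega\quad\text{in }\R^2,\qquad\omega(0)=\omega_0,
\end{equation}
and let $v=H*\omega$. Since $\div u=0$, no $L^q$ norm of $\omega$ increases. Hence $\|v\|_{L^\infty}+\|\nabla v\|_{L^2\cap L^p}\le C$. With $\mathbb P$ the Leray projector,
\begin{equation}\label{eqv}
\partial_tv+\mathbb P(\omega u^\perp)=\Delta v .
\end{equation}
We define
\[
R_i=\gamma_iH_\e(\cdot-h_i),\qquad V_i=v+\sum_{j\ne i}R_j,\qquad z=u-\sum_iR_i-v .
\]
Then $z\in L^\infty L^2\cap L^2H^1$. The vorticity of $R_i$ equals $\gamma_i/(\pi\e^2)$ in the $i$-th disk and vanishes outside, and $u$ is rigid in this disk. Therefore $\partial_tR_i+(\curl R_i)u^\perp$ is a gradient, and
\[
\int\nabla R_i:\nabla\varphi=\int\curl R_i\,\curl\varphi=M_i\Omega_i(\varphi)\qquad(\varphi\in\V(h)).
\]
Moreover $(u\cdot\nabla)u=(\curl u)u^\perp+\nabla|u|^2/2$. Subtracting from \eqref{weak}, we get
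\begin{equation}\label{eqz}
\partial_tz+(\curl z)u^\perp-\Delta z=0\quad\text{on }\V(h).
\end{equation}

The field $z$ is not rigid in the disks. Let $\Psi_i(t,\cdot)$ be a stream function of $V_i(t,h_i+\cdot)$, and set
\[
c_i=\mathcal C_\e[\Psi_i](\cdot-h_i),\qquad\bar\ell_i=\nabla^\perp\Pi_\e\Psi_i,\qquad c=\sum_ic_i,\qquad w=z-c,\qquad\zeta=\curl w .
\]
Lemma~\ref{lem:corr} shows that $w(t)\in\V(h(t))$ and
\begin{equation}\label{ch}
\|c\|_{L^\infty\cap H^1}+|\bar\ell_i-V_i(h_i)|\le C\e^{1-a},\qquad h_i'=\bar\ell_i+\ell_i(w),\qquad\|w(0)\|_{H^1}\le C\e^\kappa .
\end{equation}
The embedding $H^1\subset L^p$ gives
\begin{equation}\label{sob}
\|\varphi\|_{L^2(B(h_i,2\e))}\le C\e^{1-a}\|\varphi\|_{H^1},\qquad|\ell_i(w)|\le C\e^{-a}\|w\|_{H^1}.
\end{equation}

\begin{Lemma}\label{lem:res}
We have
\begin{equation}\label{eqw}
\partial_tw+\zeta u^\perp-\Delta w=F\ \text{ on }\V(h),\qquad\|F\|_{H^{-1}}\le C\e^{1-2a}(1+\|w\|_{H^1}).
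\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{eqz}, $F=-\partial_tc-(\curl c)u^\perp+\Delta c$. The last term is bounded by \eqref{ch}. On the support of $c$ we have $|u-w|\le C/\e$, so \eqref{sob} yields
\[
\Big|\int(\curl c)u^\perp\cdot\varphi\Big|\le C\e^{1-a}\big(\e^{-a}+\|w\|_{H^1}\big)\|\varphi\|_{H^1}.
\]
Next, $\partial_tc_i=\mathcal C_\e[\partial_t\Psi_i](\cdot-h_i)-h_i'\cdot\nabla c_i$, and the second term is at most $C\e^{2-a}|h'|$ in $H^{-1}$. Near the origin and up to a constant, $\partial_t\Psi_i$ is the sum of a function bounded by $C|h'|$ and of a translate of $\omega-\Delta^{-1}\div(\omega u)$. Let $1/q=1/2+1/p$. Since $q<2$ and $|H_\e|\le|H|$,
\[
\|\Delta^{-1}\div(\omega u)\|_{L^p}\le C\|\omega u\|_{L^q}\le C(1+\|w\|_{L^2}).
\]
By \eqref{ch} and \eqref{sob}, $|h'|\le C(1+\e^{-a}\|w\|_{H^1})$. Lemma~\ref{lem:corr} now gives $\|\partial_tc\|_{H^{-1}}\le C\e^{1-a}(1+\|w\|_{H^1})$.
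\end{proof}

At fixed $\e$, $u-w$ is bounded and $\zeta w^\perp$ equals $\div(w\otimes w)$ up to a gradient. So Lemma~\ref{lem:fixed}(ii) applies to \eqref{eqw}. We have
\[
\int\zeta u^\perp\cdot w=\int w\otimes w:D(u-w),
\]
and the contribution of $v+c$ is at most $C\|w\|_{L^4}^2$. Computing $D(H_\e)$ in polar coordinates $(r,\vartheta)$ centered at $h_i$, we obtain
\begin{equation}\label{energy}
\frac12\frac d{dt}\|w\|_{L^2}^2+\|\nabla w\|_{L^2}^2\le C\|w\|_{L^2}\|\nabla w\|_{L^2}+\|F\|_{H^{-1}}\|w\|_{H^1}+C\sum_i|\mathcal B_i|,
\end{equation}
where $\mathcal B_i=\int_{r>\e}r^{-2}w_rw_\vartheta\,dx$.

To study $\mathcal B_i$, write $w=\nabla^\perp\psi$ and $\psi=\sum_n\psi_n(r)e^{in\vartheta}$, and put $g_n=\psi_n/r$. Rigidity means that, for $r\le\e$, $g_1$ is constant and $\psi_n=0$ for $n\ge2$. From now on $\|\cdot\|$ is the norm of $L^2((\e,\infty),r\,dr)$. We define
\[
X_{i,1}=\|r^{-a}g_1'\mathbf 1_{r<1}\|,\qquad X_{i,n}=\|r^{-a-2}\psi_n\mathbf 1_{r<1}\|\quad(n\ge2).
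\]

\begin{Lemma}\label{lem:bad}
For $n_0\ge2$ and $\e<\delta<1/2$,
\[
|\mathcal B_i|\le\frac C{n_0^2}\|\nabla w\|_{L^2}^2+C_{n_0}\delta^a\Big(\|w\|_{H^1}^2+\sum_{n=1}^{n_0}X_{i,n}^2\Big)+\frac1{\delta^2}\|w\|_{L^2}^2 .
\]
\end{Lemma}

\begin{proof}
The region $r>\delta$ gives the last term. By Parseval's identity, the rest is
\[
4\pi\sum_{n\ge1}n\int_\e^\delta\Im(g_n\overline{g_n'})\,dr .
\]
Two polar components of $\nabla^2\psi$ have Fourier coefficients $ing_n'$ and $g_n'-(n^2-1)g_n/r$. Hence
\[
\sum_{n\ge1}\big(n^2\|g_n'\|^2+(n^2-1)^2\|g_n/r\|^2\big)\le C\|\nabla w\|_{L^2}^2 .
\]
This bounds the sum over $n>n_0$. A mode $2\le n\le n_0$ contributes at most $C\delta^aX_{i,n}\|\nabla w\|_{L^2}$. For $n=1$, use $\int_\e^\delta|g_1'|\,dr\le C\delta^aX_{i,1}$ and $\sup_{(\e,1)}|g_1|\le C(X_{i,1}+\|w\|_{L^2})$.
\end{proof}

\subsection{Weighted estimates near a disk}

The following fact is proved in Section~\ref{sec:bessel}. Here $K_\mu$ is the modified Bessel function, and square roots are principal.

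\begin{Proposition}\label{prop:bessel}
Let $b\ge0$, $\Re\xi>0$ and $\mu=\sqrt\xi$. There is $C$ such that, for $\Re\lambda\ge0$, $\lambda\ne0$ and $r\ge1$, we have $K_\mu(\sqrt\lambda)\ne0$ and
\begin{gather}
\Big|\frac{K_\mu(\sqrt\lambda r)}{K_\mu(\sqrt\lambda)}\Big|\le Cr^{-\Re\mu}e^{-|\lambda|^{1/2}(r-1)/2},\label{Kup}\\
|y|\ge\frac1{C(1+|\lambda|^{1/2})},\qquad\text{where}\quad y=\int_1^\infty r^{-1-b}\,\frac{K_\mu(\sqrt\lambda r)}{K_\mu(\sqrt\lambda)}\,dr.\label{ylow}
\end{gather}
\end{Proposition}

Fix $n\ge1$ and $\alpha\in\R$, and set
\[
\Delta_n=\partial_r^2+\frac1r\partial_r-\frac{n^2}{r^2},\qquad L=-\Delta_n+\frac{in\alpha}{r^2},\qquad\mu=\sqrt{n^2+in\alpha}.
\]
We use the bilinear pairing $(f,g)=\int_\e^\infty fg\,r\,dr$ and the Hilbert space $\D$ with norm
\[
\|\eta\|_\D^2=\|r^a\eta''\|^2+\|r^{a-1}\eta'\|^2+\|r^{a-2}\eta\|^2 .
\]
Let $\D_n\subset\D$ be defined by $\e\eta'(\e)=\eta(\e)$ if $n=1$, and by $\eta(\e)=\eta'(\e)=0$ if $n\ge2$.

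For $n\ge2$, let $S$ be the inverse of $\Delta_n$ on $(\e,\infty)$ with the Dirichlet condition. Its kernel with respect to $s\,ds$ is bounded by $\min(r/s,s/r)^n$. Since $n>1+a$, Young's inequality in the variable $\log r$ gives
\begin{equation}\label{S}
\|r^{-a-2}Sf\|\le C\|r^{-a}f\|.
\end{equation}

\begin{Theorem}\label{thm:model}
Let $Z\in L^2(0,t_0;L^2(r\,dr))$ have bounded support, and let $G\in L^2(0,t_0;\D_n')$. Extend both by zero to $t<0$, and assume that
\[
\frac d{dt}(Z,\eta)+(Z,L\eta)=\langle G,\eta\rangle\qquad\text{for all }\eta\in\D_n,
\]
in the sense of distributions on $(-\infty,t_0)$. Then, for $t<t_0$,
\begin{align*}
\int_0^t\|r^{-a}Z\|^2&\le C\int_0^t\|G\|_{\D_n'}^2&&\text{if }n=1,\\
\int_0^t\|r^{-a-2}SZ\|^2&\le C\int_0^t\Big(\|G\|_{\D_n'}^2+\e^{2(n-1-a)}|(Z,r^{-n})|^2\Big)&&\text{if }n\ge2 .
\end{align*}
The constant depends only on $n$, $\alpha$ and $a$.
\end{Theorem}

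\begin{proof}
The statement is invariant under $(t,r)\mapsto(t/\e^2,r/\e)$, so we take $\e=1$.

\emph{Step 1: the Robin problem.} For $\Re\lambda>0$, consider $(\lambda+L)\eta=g$ with $\eta'(1)=\eta(1)$. Pair the equation with $r^{2k}\bar\eta$ and put $f=r^k\eta$:
\begin{equation}\label{robin}
\lambda\|f\|^2+|f(1)|^2+\|f'\|^2+(\mu^2-k^2)\|f/r\|^2+2ik\Im(f',\bar f/r)=(r^kg,\bar f).
\end{equation}
If $|k|<1$, the real part of the left side is coercive.

Take first $k=a$. The Lax--Milgram lemma gives a unique solution $\eta=R(\lambda)g$ with $r^a\eta\in H^1$, holomorphic in $\lambda$. The real and imaginary parts of \eqref{robin} give $|\lambda|\,\|r^a\eta\|\le C\|r^ag\|$. Take next $k=a-1$. The real part gives $\|r^{a-2}\eta\|+\|r^{a-1}\eta'\|\le C\|r^ag\|$. Using the equation for $\eta''$, we obtain
\begin{equation}\label{Rl}
\|R(\lambda)g\|_\D\le C\|r^ag\|\qquad(\Re\lambda>0).
\end{equation}

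\emph{Step 2: the Laplace transform.} Assume for the moment that the equation holds for all times, with $Z$ and $G$ compactly supported in time. Extend $G$ to $\D$ by orthogonal projection. Denote Laplace transforms by hats, and define $Z_0(\lambda)$ by $(Z_0,g)=\langle\hat G,R(\lambda)g\rangle$. By \eqref{Rl}, $\|r^{-a}Z_0\|\le C\|\hat G\|_{\D_n'}$. If $n=1$, then $R(\lambda)g\in\D_1$, and therefore $\hat Z=Z_0$.

If $n\ge2$, then $(\lambda+L)(\hat Z-Z_0)=0$ on $(1,\infty)$. Since $r^{-a}(\hat Z-Z_0)$ is square integrable, $\hat Z-Z_0$ is a multiple of $K_\mu(\sqrt\lambda r)$. Proposition~\ref{prop:bessel} with $b=n-2$ allows us to write
\[
\hat Z=Z_0+\big((\hat Z,r^{-n})-(Z_0,r^{-n})\big)k_\lambda,\qquad k_\lambda(r)=\frac{K_\mu(\sqrt\lambda r)}{y\,K_\mu(\sqrt\lambda)}.
\]
Here $|(Z_0,r^{-n})|\le C\|r^{-a}Z_0\|$, because $n>1+a$. By \eqref{Kup}, \eqref{ylow} and $\Re\mu\ge2$, the function $k_\lambda$ is bounded in $L^1(1,2)$ and in $L^2((2,\infty),r\,dr)$, uniformly in $\lambda$. The kernel bound for $S$ and \eqref{S} give $\|r^{-a-2}Sk_\lambda\|\le C$.

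\emph{Step 3: conclusion.} In both cases, the quantity to be estimated is obtained from $G$ and $(Z,r^{-n})$ through a multiplier which is bounded and holomorphic in $\Re\lambda>0$. By the Plancherel and Paley--Wiener theorems, this map is bounded on $L^2$ in time and is causal. In the general case, multiply $Z$ by a cutoff in time, equal to $1$ on $[0,t]$ and vanishing near $t_0$. This adds a source in $L^2(\D_n')$ supported after time $t$. By causality, it has no effect on $[0,t]$.
\end{proof}

\begin{Proposition}\label{prop:local}
Let $t<T_\e$, and assume $\|w\|_{L^2}\le\e^{2a}$ on $[0,t]$. Then, for all $i$ and $n\ge1$,
\[
\int_0^tX_{i,n}^2\le C_n\Big(\int_0^t\|w\|_{H^1}^2+\e^{2\kappa-2a}\Big).
\]
\end{Proposition}

\begin{proof}
We use coordinates centered at $h_i(t)$, and take $\alpha=\gamma_i/(2\pi)$. Given $\eta\in\D_n$, extend it to $r<\e$ by $\eta(\e)r/\e$, and set $\varphi=\nabla^\perp(\chi\eta e^{-in\vartheta})$. This field belongs to $\V(h)$ after complexification. It is constant in the disk and supported in $r\le2$, so
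\begin{equation}\label{phi}
\|\varphi\|_{L^2(r>\e)}\le C\|\eta\|_\D,\qquad\|\varphi\|_{H^1}\le C\e^{-a}\|\eta\|_\D .
\end{equation}
Test \eqref{eqw} with $\varphi$ times a function of time. The motion of the frame replaces $u$ by
\[
u-h_i'=\gamma_iH_\e+\beta+(w-\ell_i(w)),\qquad\beta=V_i+c_i-\bar\ell_i .
\]
The field $\beta$ is bounded for $r<2$ and vanishes in the disk. The $n$-th mode $\zeta_n=\Delta_n\psi_n$ of $\zeta$ also vanishes in the disk. We find
\[
\frac d{dt}(\zeta_n,\chi\eta)+(\zeta_n,L(\chi\eta))=\frac1{2\pi}\Big(\int\zeta\beta^\perp\cdot\varphi-\int w\cdot\big((w-\ell_i(w))\cdot\nabla\big)\varphi-\langle F,\varphi\rangle\Big).
\]
By \eqref{phi}, \eqref{sob} and Ladyzhenskaya's inequality, the right side is at most
\[
C\big(\|\nabla w\|_{L^2}+\e^{-2a}\|w\|_{L^2}\|w\|_{H^1}+\e^{-a}\|F\|_{H^{-1}}\big)\|\eta\|_\D .
\]
The commutator $(\zeta_n,[L,\chi]\eta)$ is at most $C\|\nabla w\|_{L^2}\|\eta\|_\D$, and $\|r^{-a}\zeta_n(0)\|\le C\e^{\kappa-a}$. Hence $Z=\chi(\zeta_n-\zeta_n(0))$ satisfies the hypothesis of Theorem~\ref{thm:model}. On $[0,t]$, by \eqref{eqw} and $1-2a>\kappa$,
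\[
\|G\|_{\D_n'}\le C\big(\|w\|_{H^1}+\e^{\kappa-a}\big).
\]

If $n=1$, then $(r^3g_1')'=r^2\zeta_1$ and $g_1'(\e)=0$. Hardy's inequality gives $X_{i,1}\le C\|r^{-a}\chi\zeta_1\|$, and the claim follows.

If $n\ge2$, then $\psi_n(\e)=\psi_n'(\e)=0$. Two integrations by parts give
\[
|(\chi\zeta_n,r^{-n})|=|(\psi_n,\Delta_n(\chi r^{-n}))|\le C\|w\|_{L^2}.
\]
Moreover $\chi\psi_n=S(\chi\zeta_n+[\Delta_n,\chi]\psi_n)$, where the commutator is supported in $1\le r\le2$. By \eqref{S},
\[
X_{i,n}\le\|r^{-a-2}SZ\|+C\e^{\kappa-a}+C\|w\|_{L^2},
\]
and Theorem~\ref{thm:model} concludes the proof.
\end{proof}

\subsection{Uniform estimates on the remainder and on the solid velocities}

\begin{Proposition}\label{prop:unif}
For $\e$ small enough,
\begin{gather}
\|z\|_{L^\infty(0,T_\e;L^2)}+\|z\|_{L^2(0,T_\e;H^1)}\le C\e^{\kappa-a},\label{zest}\\
\|h_i'-V_i(h_i)\|_{L^2(0,T_\e)}\le C\e^{\kappa-2a},\qquad\|2\pi\e^2\theta_i'-\gamma_i\|_{L^2(0,T_\e)}\le C\e.\label{hest}
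\end{gather}
\end{Proposition}

\begin{proof}
Consider the largest interval starting at $0$ on which $\|w\|_{L^2}\le\e^{2a}$. Integrate \eqref{energy} in time, and insert Lemma~\ref{lem:res}, Lemma~\ref{lem:bad} and Proposition~\ref{prop:local}. Choose first $n_0$ large, then $\delta$ small, both independent of $\e$. For small $\e$, all the terms in $\int\|\nabla w\|_{L^2}^2$ on the right are absorbed, and
\[
\|w(t)\|_{L^2}^2+\int_0^t\|\nabla w\|_{L^2}^2\le C\int_0^t\|w\|_{L^2}^2+C\e^{2\kappa-2a}.
\]
By Gronwall's lemma, the left side is at most $C\e^{2\kappa-2a}$. Since $\kappa-a>2a$ and $w$ is continuous in $L^2$, the interval is all of $[0,T_\e]$.

Now \eqref{zest} and the first bound in \eqref{hest} follow from \eqref{ch} and \eqref{sob}. For the second one, note that $\theta_i'=\gamma_i/(2\pi\e^2)+\Omega_i(w)$ and $|\Omega_i(w)|\le C\e^{-1}\|\nabla w\|_{L^2}$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

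We restore the superscript $\e$ on the objects of Section~\ref{sec:est}.

\subsection{First convergences}\label{sec:conv}

By \eqref{hest}, $h^\e$ is bounded in $H^1(0,T_\e)$. Thus $T_\e$ is bounded below, and the disks stay in a fixed ball. Let $\varrho\ge1$ be smooth, equal to $1$ on a much larger ball and to $|x|$ near infinity. On the support of $\nabla\varrho$, the field $u^\e-z^\e$ is bounded. Multiplying \eqref{lin} by $\varrho^2\omega^\e$ gives
\[
\frac d{dt}\|\varrho\omega^\e\|_{L^2}^2+2\|\varrho\nabla\omega^\e\|_{L^2}^2\le C\|\varrho\omega^\e\|_{L^2}^2+C\|z^\e\|_{L^2}\|\omega_0\|_{L^\infty}\|\varrho\omega^\e\|_{L^2}.
\]
So $\varrho\omega^\e$ is bounded in $L^\infty L^2\cap L^2H^1$. The fields $v^\e$ are bounded and uniformly H\"older continuous in $x$. By \eqref{eqv}, $\partial_tv^\e$ is bounded in $L^2(L^2+L^{3/2})$.

Extend $h^\e$, $\omega^\e$ and $v^\e$ as constants in time after $T_\e$. Along a subsequence, $T_\e\to T_\infty>0$ and $h^\e\to h$ uniformly. Moreover $\omega^\e\to\omega$ weakly-$*$ in $L^\infty$, and $v^\e\to v=H*\omega$ locally uniformly in $(t,x)$. With \eqref{zest}, $u^\e$ converges to $v+\sum\gamma_jH(\cdot-h_j)$ in $C_tL^q_{\rm loc}$ for $q<2$, on compact subintervals of $[0,T_\infty)$.

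We can therefore pass to the limit in \eqref{lin} and in \eqref{hest}. The pair $(\omega,h)$ solves \eqref{VW} on $[0,T_\infty]$. If $T_\infty<T$, then two of the points $h_i(T_\infty)$ are at distance $d$.

\subsection{Uniqueness for the limit system}

\begin{Proposition}\label{prop:uniq}
Two solutions of \eqref{VW} on $[0,T]$ with the same data coincide.
\end{Proposition}

\begin{proof}
Let $\bar g$ be the angular mean of $g$. Then
\[
\Big|\int(H\cdot\nabla f)g\Big|=\frac1{2\pi}\Big|\int\frac{\partial_\vartheta f}{r}\,\frac{g-\bar g}r\Big|\le C\|\nabla f\|_{L^2}\|\nabla g\|_{L^2},
\]
and this form is antisymmetric. This justifies the energy estimate below.

Let $(\omega,h)$ and $(\tilde\omega,\tilde h)$ be two solutions, and $\delta=|h-\tilde h|$. We may work on an interval where $\delta$ is small. With $r_0$ small and fixed, set
\[
\Phi(t,x)=x+\sum_i\chi\Big(\frac{x-h_i}{r_0}\Big)(\tilde h_i-h_i),\qquad\varpi=\tilde\omega\circ\Phi,\qquad f=\varpi-\omega .
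\]
Near $h_i$, $\Phi$ is the translation which sends $h_i$ to $\tilde h_i$. The singular parts of the two velocities therefore cancel, and
\[
\partial_tf+u\cdot\nabla f-\nu\Delta f=\div(A\nabla\varpi)+\beta\cdot\nabla\varpi,
\]
with $|A|\le C\delta$ and
\[
|\beta|+|h'-\tilde h'|\le C\big(\delta+\|\tilde v\circ\Phi-v\|_{L^\infty}\big).
\]
Write $\tilde v\circ\Phi-v=(\tilde v\circ\Phi-\tilde v)+H*(\tilde\omega-\varpi)+H*f$. The classical log-Lipschitz estimate for the kernel $H$ bounds the first two terms by $C\delta|\log\delta|$. With $\varrho$ as above, the third is at most
\[
C\|f\|_{L^{3/2}\cap L^3}\le C\big(\|\varrho f\|_{L^2}+\|\nabla f\|_{L^2}\big).
\]
Multiply the equation by $\varrho^2f$ and use Young's inequality. As long as it is small, $Y=\delta^2+\|\varrho f\|_{L^2}^2$ satisfies
\[
Y'\le C\big(1+\|\varrho\nabla\varpi\|_{L^2}^2\big)\,Y|\log Y|,\qquad Y(0)=0 .
\]
The coefficient is integrable in time, so $Y=0$ by Osgood's lemma.
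\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{main}]
Section~\ref{sec:conv}, applied to the data of Example~\ref{ex}, gives a local solution of \eqref{VW}. By Proposition~\ref{prop:uniq}, there is a unique maximal solution on some $[0,T^*)$. Suppose that $T^*<\infty$ and that the distances between the $h_i$ are bounded below. Apply Section~\ref{sec:conv} with $T>T^*$ and $d$ smaller than this bound. By uniqueness, the distance $d$ is not reached at time $T_\infty\le T^*$. Hence $T_\infty=T$, a contradiction.

Now let $T<T'<T^*$. Apply Section~\ref{sec:conv} on $[0,T']$, with $d$ smaller than all the distances $|h_i-h_j|$ on this interval. Every subsequence has the same limit, and $T_\infty=T'$. Thus $T_\e>T$ for small $\e$, and the whole family converges. The stated topologies follow from \eqref{zest} and \eqref{hest}.

If $\omega_0=0$, then $v^\e=0$. By \eqref{hest}, $h^\e$ solves the point vortex system with an error $O(\e^{\kappa-2a})$ in $L^2(0,T)$. Since $a$ is arbitrarily small, Gronwall's lemma and \eqref{zest} give \eqref{rate}.
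\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We use the mean-field limit for point vortices with circulations $1/N$, see \cite[Theorem 1]{Se}. For suitable distinct initial positions, the empirical measure $\mu_N(t)$ converges weakly to $\curl u^E(t)$, uniformly on $[0,T]$. The kernel $H$ is the sum of a continuous function vanishing at infinity and of an arbitrarily small function in $L^q$. Hence $H*\mu_N\to u^E$ in $C([0,T];L^q_{\rm loc})$.

Vortices of the same sign do not collide, by conservation of the Hamiltonian and of the moment of inertia. For each $N$, apply Theorem~\ref{main} with $\omega_0=0$, and choose $\e_N$ so small that $\sup_{[0,T]}\|u^N-H*\mu_N\|_{L^{2-1/N}(B(0,N))}\le N^{-3}$.
\end{proof}

\section{Proof of Proposition~\ref{prop:bessel}}\label{sec:bessel}

The high Reynolds number analogue of \eqref{ylow} concerns a primitive of the Airy function. It underlies the work of Wasow \cite{Wa} and Romanov \cite{Ro} on plane Couette flow. We argue directly on the differential equation.

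Let $\Re\xi\ge0$, $\Re\lambda\ge0$ and $\lambda\ne0$. The function $f(s)=K_\mu(\sqrt\lambda e^{-s})$ is entire in $\xi=\mu^2$ and solves
\begin{equation}\label{ode}
f''=(\xi+\lambda e^{-2s})f .
\end{equation}
As $s\to-\infty$, $f$ and $f'$ decay faster than any exponential. Since $(|f|^2)''\ge2|f'|^2$, the modulus $|f|$ is positive and increasing. In particular $K_\mu(\sqrt\lambda)\ne0$, and
\[
y=\frac1{f(0)}\int_{-\infty}^0e^{bs}f(s)\,ds .
\]
We shall prove that $y\notin(-\infty,0]$, first when $\xi$ and $\lambda$ are imaginary. The point of view is that of the plane curve with velocity $f$.

\subsection{A lower bound for chords}

\begin{Lemma}\label{lem:chord}
Let $q$ be smooth, nonnegative, nondecreasing and concave on $[0,\infty)$. Let $f''=iqf$, with $f(0)=1$, $f'(0)=A_0+ik_0$ and $A_0,k_0\ge0$. Then $I(s)=\int_0^sf$ satisfies, for $s>0$,
\[
\Re(\bar If)>0,\qquad|I(s)|\ge s+A_0s^2/2 .
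\]
\end{Lemma}

\begin{proof}
Set $m=|f|^2$, $J=\Im(\bar ff')$, $P+iQ=\bar If$ and $\mathcal Jg(s)=\int_0^s(s-x)g(x)\,dx$. From $J'=qm$, $m''=2|f'|^2$ and $(|f'|^2)'=2qJ$, we get
\begin{equation}\label{mJ}
J=k_0+\int_0^sqm,\qquad m'=2A_0+2|f'(0)|^2s+4\mathcal J(qJ).
\end{equation}
So $m$ is convex and nondecreasing. We also have
\[
P''=\tfrac32m'-qQ,\qquad Q''=qP+J,\qquad P(0)=Q(0)=Q'(0)=0,\quad P'(0)=1 .
\]
On an interval $[0,s]$ where $P\ge0$, we have $Q\ge0$. Hence $P\le P^+:=m(0)s+\frac32\int_0^s(m-m(0))$ and $Q\le\mathcal J(qP^++J)$. We claim that
\begin{equation}\label{claim}
q\,\mathcal J(qP^++J)\le6\,\mathcal J(qJ).
\end{equation}

Both sides are linear in $(k_0,m)$, and $m$ is a positive superposition of $1$ and of functions $(x-x_0)_+$. After a translation, which preserves the hypotheses on $q$, three cases remain. By homogeneity, we check \eqref{claim} at $s=1$ with $q(1)=1$. Concavity gives $q(x')\ge x'q(x)/x$ for $x'\le x$, and so $qP^+\le cJ$ with the following values of $c$:
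\[
\begin{array}{c|c|c|c|c}
(k_0,m)&P^+&J&c&j\\\hline
(1,0)&0&1&0&0\\
(0,1)&x&\ge qx/2&2&1\\
(0,x)&3x^2/4&\ge qx^2/3&9/4&2
\end{array}
\]
Since $q(x)\ge x$, it suffices that $\int_0^1(1-x)J\,(6x-1-c)\,dx\ge0$. In each case $J/x^j$ is nondecreasing. The mean of $x$ for the measure $(1-x)J\,dx$ is thus at least $(j+1)/(j+3)$. Six times this number is $2$, $3$, $18/5$, whereas $1+c$ is $1$, $3$, $13/4$. This proves \eqref{claim}.

By \eqref{mJ} and \eqref{claim}, $P''\ge3A_0+3A_0^2s$ as long as $P\ge0$. So $P$ stays positive, and $P\ge(s+A_0s^2/2)(1+A_0s)$. We conclude with $(|I|^2)'=2P$.
\end{proof}

\subsection{Imaginary parameters}

\begin{Lemma}\label{lem:imag}
If $b\ge0$, $\xi,\lambda\in i\R$ and $\lambda\ne0$, then $y\notin(-\infty,0]$.
\end{Lemma}

\begin{proof}
Up to conjugation, \eqref{ode} reads $f''=iqf$, where $q$ is increasing, concave and negative near $-\infty$. We show that for all $s$,
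\[
y(s):=\frac{e^{-bs}}{f(s)}\int_{-\infty}^se^{bx}f(x)\,dx\notin(-\infty,0].
\]
Write $f=\rho e^{i\phi}$, $A=\rho'/\rho>0$ and $k=\phi'$. Then
\begin{equation}\label{polar}
\rho''=k^2\rho,\qquad k\rho^2=\int_{-\infty}^sq\rho^2 .
\end{equation}
So $\rho$ is convex, and there is $s_1\le\infty$ such that $k<0$ before $s_1$ and $k>0$ after $s_1$. The curvature $c=k/\rho$ satisfies $c'=(q-3Ak)/\rho$, and differentiation shows that
\begin{equation}\label{curv}
\rho^3(q-3Ak)=\int_{-\infty}^s\rho^3(q'-3k^3).
\end{equation}
Hence $|c|$ is strictly decreasing on $(-\infty,s_1]$.

\emph{Step 1: the case $s\le s_1$.} We use the argument of the Tait--Kneser theorem on spirals. In the variable $\sigma=\phi(x)-\phi(s)\ge0$, $\Im y(s)$ is a positive multiple of $\int e^{bx}|c(x)|^{-1}\sin\sigma\,d\sigma$. The weight is strictly decreasing in $\sigma$. Therefore
\begin{equation}\label{Imy}
\Im y(s)>0\qquad(s\le s_1).
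\end{equation}

From now on $s_1<\infty$, so $q$ vanishes at some point before $s_1$. Translating and dilating $s$, which only changes $b\ge0$, we arrange that $q(0)=0$ and $q(s_1)=s_1>0$. By concavity,
\[
q'(0)\ge1,\qquad q(s)\ge s\ \text{ on }[0,s_1],\qquad q(s)\le s\ \text{ elsewhere}.
\]
We also normalize $\rho(0)=1$ and $\phi(s_1)=0$, and write $A_0=A(0)$.

\emph{Step 2: the length of the curve before $s_1$.} For $s\le s_1$, the monotonicity of $|c|$ gives
\[
(\rho')^2=\int_{-\infty}^s2c^2\rho^3\rho'\ge\tfrac12c^2\rho^4,\qquad\text{that is,}\qquad|k|\le\sqrt2A .
\]
For $s<0$, \eqref{curv} gives $3A|k|\ge|q|\ge|s|$. Thus $A^2\ge|s|/(3\sqrt2)$, and
\[
\int_{-\infty}^0\rho\le\int_0^\infty\exp\Big(-\tfrac23(3\sqrt2)^{-1/2}x^{3/2}\Big)dx=\frac3{\sqrt2}\,\Gamma\Big(\frac53\Big)<2 .
\]
By convexity, $\rho(s)\ge(1+A_0s)_+$ for all $s$. Then \eqref{curv} at $s=0$ gives $3\sqrt2A_0^2\ge1/(4A_0)$, so $A_0\ge3/8$. Since $k(s_1)=0$, \eqref{polar} gives
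\[
\sqrt2A_0\ge|k(0)|=\int_0^{s_1}q\rho^2\ge\frac{s_1^2}2+\frac{2A_0s_1^3}3+\frac{A_0^2s_1^4}4\ge\Big(\frac23+\frac1{\sqrt2}\Big)A_0s_1^3 .
\]
Hence $s_1<1.01$. With $\rho_1=\rho(s_1)\ge1+3s_1/8$, convexity yields
\begin{equation}\label{tail}
\Lambda:=\int_{-\infty}^{s_1}\rho\le2+\frac{s_1}2(1+\rho_1).
\end{equation}

\emph{Step 3: the case $0<\tau:=s-s_1\le1.9$.} As $\rho$ increases, $0<k(s)\le\int_{s_1}^sq$. Therefore
\[
0<\phi(s)\le\frac{s_1\tau^2}2+\frac{\tau^3}6<3<\pi .
\]
Together with \eqref{Imy} at $s_1$, this shows that $\int_{-\infty}^se^{bx}f$ has its argument in $(0,\pi)$. So does $f(s)$. Hence $y(s)\notin(-\infty,0]$.

\emph{Step 4: the case $\tau>1.9$.} Let $W(x)=e^{b(x-s_1)}$, $I(x)=\int_{s_1}^xf$, and
\[
E=\int_{s_1}^sWf=I(s)+\int_{s_1}^sW'(x)\big(I(s)-I(x)\big)\,dx .
\]
Lemma~\ref{lem:chord} applies to $f/f(x)$ from any starting point $x\ge s_1$. It shows that $\Re(E/f(s))>0$. It also shows that $|I|$ increases, so
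\[
|E|\ge W(s)|I(s)|-\int_{s_1}^sW'|I|\ge|I(s)|\ge\rho_1\tau+\rho'(s_1)\frac{\tau^2}2\ge1.9\rho_1+0.675 .
\]
Here we used $\rho'(s_1)\ge3/8$. By \eqref{tail},
\[
|E|-\Lambda\ge\Big(1.9-\frac{s_1}2\Big)\Big(1+\frac{3s_1}8\Big)-1.325-\frac{s_1}2=0.575-0.2875s_1-0.1875s_1^2>0.09 .
\]
Thus $W(s)y(s)$ is the sum of $E/f(s)$, which has positive real part, and of a number of strictly smaller modulus. Such a sum is not in $(-\infty,0]$.
\end{proof}

\subsection{End of the proof}

\emph{Extension in $\xi$.} Fix $\lambda\in i\R\setminus\{0\}$ and $b>0$. We check that $y\to0$ as $|\xi|\to\infty$ with $\Re\xi\ge0$. Let $s<0$, and multiply \eqref{ode} by $\eta^2\bar f$, with $\eta\in C_c^\infty(s,0)$ real and non-zero. The real part gives $\|\eta f'\|_{L^2}\le2\|\eta'f\|_{L^2}$. The full identity then gives
\[
(|\xi|-C_s)\|\eta f\|_{L^2}^2\le8\|\eta'f\|_{L^2}^2 .
\]
Since $|f|$ increases, $f(s)/f(0)\to0$, and $y\to0$ by dominated convergence.

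For $\delta>0$, the function $y+\delta$ is thus holomorphic in $\Re\xi>0$ and continuous up to the boundary, including infinity. Its boundary values avoid $(-\infty,0]$ by Lemma~\ref{lem:imag}. By the argument principle it has no zero. Hurwitz's theorem extends this to all $b\ge0$ and $\delta\ge0$, because the limits do not vanish on $i\R$. So $y\notin(-\infty,0]$ for $\Re\xi>0$, $b\ge0$ and $\lambda\in i\R\setminus\{0\}$.

\emph{Extension in $\lambda$.} Fix $\Re\xi>0$ and $b\ge0$. In the sector $|\arg x|\le\pi/4$, $K_\mu$ has no zeros, and
\[
K_\mu(x)\sim\tfrac12\Gamma(\mu)(x/2)^{-\mu}\quad(x\to0),\qquad K_\mu(x)\sim\sqrt{\pi/(2x)}\,e^{-x}\quad(x\to\infty),
\]
see \cite[\S10.25, \S10.30]{DLMF}. These facts give two-sided bounds for $|K_\mu|$, from which \eqref{Kup} follows. By dominated convergence,
\[
y\to\frac1{\mu+b}\quad(\lambda\to0),\qquad\sqrt\lambda\,y\to1\quad(\lambda\to\infty).
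\]
The argument principle and Hurwitz's theorem, now in the variable $\lambda$, show that $y\ne0$ for $\Re\lambda\ge0$. Together with the two limits, this gives \eqref{ylow}. \qed

\section{Final remarks and comments}

\subsection{The torques and the initial circulations}

A circulation $\gamma$ around a disk dissipates energy at the rate $\nu\gamma^2/(\pi\e^2)$, which is exactly the power of the torque $2\nu\gamma$. The rotational energy of the disk is only of order $\gamma^2$, so a massless disk needs a torque to keep its circulation. The value $M_i=0$ is allowed in Theorem~\ref{main}, and such a disk is carried by the flow in the limit.

Assumption \eqref{data} says that the circulations are already established at time $0$. A start from rest would correspond to the measure $\omega_0=-\sum_i\gamma_i\delta_{h_{i,0}}$, and is not covered. We have also not quantified the radius $\e_N$ in Corollary~\ref{cor}.

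\subsection{Other densities and shapes}

The equality of the densities is used in \eqref{eqz}, and it is the reason why the first mode satisfies a dissipative Robin condition. For another density, this mode is coupled to the acceleration of the disk, and a different spectral problem appears. We do not know whether Theorem~\ref{main} holds for all densities. For bodies other than disks there is no explicit rotating flow, and the present method does not apply.

\end{document}
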